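\documentclass[10pt,leqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IT}{\mathbb{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\dv}{\operatorname{div}}
\numberwithin{equation}{section}

\title[The Kato and Serrin theorems without vertical viscosity]{The Kato and Serrin theorems without vertical viscosity and the three limits of the hydrostatic approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that two classical regularity theorems for the $3D$ Navier-Stokes equations do not need the vertical viscosity. With horizontal viscosity only, smooth data which are small in $L^3$ give global smooth solutions, and the Serrin condition excludes blow-up. For the rescaled equations of the hydrostatic approximation, with aspect ratio $\eps$ and vertical viscosity $\delta$, we prove global regularity for large data under an explicit condition on $\eps$. It involves only the $L^2$- and $L^3$-norms of the data, and it is the same for all $\delta\ge0$. The three limits of the hydrostatic approximation are then justified for data without any derivative, for instance for bounded data. In particular, the primitive equations with only horizontal viscosity have global weak solutions for all bounded data, and for almost every randomization of any $L^2$-datum. The main new tool is a velocity-dependent change of unknown which removes part of the pressure and yields Gaussian integrability of the velocity.
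\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Models of the ocean and the atmosphere describe a fluid layer of small aspect ratio $\eps$ whose vertical eddy viscosity is much weaker than the horizontal one. Normalize the horizontal viscosity to one, write the vertical one as $\eps^2\delta$, and stretch the layer to unit depth. The velocity $u=(v,w)$, with horizontal part $v=(v_1,v_2)$, then satisfies
\begin{equation}\label{eq:intro}
\left\{\begin{aligned}
\partial_tv+u\cdot\nabla v-\Delta_Hv-\delta\partial_z^2v+\nabla_Hp&=0,\\
\eps^2\big(\partial_tw+u\cdot\nabla w-\Delta_Hw-\delta\partial_z^2w\big)+\partial_zp&=0,\\
\dv u&=0 .
\end{aligned}\right.
\end{equation}
Furukawa, Giga, Hieber, Hussein, Kashiwabara and Wrona \cite{three} describe three limits as $\eps\to0$. One obtains the primitive equations with full viscosity if $\delta$ is fixed, the primitive equations with only horizontal viscosity if $\delta\to0$, and the $2D$ Navier-Stokes equations if $\delta\to\infty$. For $\eps=1$ and $\delta=0$, system \eqref{eq:intro} is the Navier-Stokes system with only horizontal viscosity.

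When $\delta$ is small, nothing smooths the velocity in $z$. The existing theory makes up for this by assumptions on vertical derivatives of the data. We show that no bound on such derivatives is needed. The solution of \eqref{eq:intro} is globally regular as soon as $U_0=(v_0,\eps w_0)$ satisfies
\begin{equation}\label{eq:small}
\eps\,\norm{U_0}_{L^3}^3\exp\big(C_0\norm{U_0}_{L^2}^3\big)\le c_0,
\end{equation}
where $c_0,C_0>0$ are absolute constants. The data have to be smooth if $\delta=0$, but no norm of their derivatives enters. For $\eps=1$ this is Kato's small data theorem with a threshold independent of the vertical viscosity. For small $\eps$ it is a large data theorem which covers the three regimes at once.

\subsection{Literature on the horizontally viscous equations}
With full viscosity, smallness in the scaling invariant space $L^3$ implies global regularity, see Kato \cite{Kato}. The conditions of Ladyzhenskaya, Prodi and Serrin exclude blow-up, see \cite{Serrin,Sohr}. The classical proofs degenerate as $\delta\to0$.

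The Navier-Stokes equations with $\delta=0$ were first studied by Chemin, Desjardins, Gallagher and Grenier \cite{CDGG} and by Iftimie \cite{Iftimie}. They treat data with $s>1/2$ vertical derivatives in $L^2$. Paicu \cite{Paicu1,Paicu2} reached a critical Besov space with half a vertical derivative. Larger classes of data were found in \cite{CheminZhang,PaicuZhang,LPZ}. All these results work with anisotropic norms which contain at least half a vertical derivative. We are not aware of an earlier small data theorem or Serrin criterion in isotropic Lebesgue spaces, apart from the elementary criterion $L^2_tL^\infty_x$. Leray's construction of weak solutions also breaks down for $\delta=0$, since the energy gives no compactness in $z$.

The primitive equations with full viscosity are globally well-posed in $H^1$ by the theorem of Cao and Titi \cite{CaoTiti}. For $\delta=0$, Cao, Li and Titi \cite{CLT1,CLT2} proved global well-posedness for data in $H^2$ and near $H^1$, see also \cite{HSW}. These results use a full vertical derivative of the data.

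\subsection{Literature on the hydrostatic approximation and the present approach}
For fixed $\delta>0$, Az\'erad and Guill\'en \cite{AG} proved weak convergence of finite energy solutions. Strong convergence with a rate was obtained in \cite{LiTiti,FGHHKW}. The regime $\delta\to0$ is treated by Li, Titi and Yuan \cite{LTY} for data in $H^1$ or $H^2$, and in \cite{three} for data with three vertical derivatives. In these works on strong convergence, regularity for small $\eps$ is inherited from the limit equation through a stability estimate. For thin domains with isotropic viscosity see Raugel and Sell \cite{RaugelSell}.

We do not compare with a limit equation. No stability estimate for the limit can be expected in $L^3$: Liao and Tan \cite{LiaoTan} recently found non-unique Leray-Hopf solutions of the primitive equations with data in $L^3$. Our argument has four steps.

First, the whole pressure gradient can be written in terms of $U=(v,\eps w)$ and $\nabla_HU$. This rests on the identity $\partial_zw=-\dv_Hv$, which is also the starting point of \cite{CDGG}. It allows us to close $L^q$-energy estimates of the kind used by Beir\~ao da Veiga \cite{BdV} with the horizontal dissipation alone.

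Second, we prove $\norm{v}_{L^q}\le C\sqrt q$ for all $q$. Bounds with this growth were introduced for partially viscous flows by Cao and Wu \cite{CaoWu}. Cao, Li and Titi \cite{CLT1} proved them for the primitive equations, where the pressure does not depend on $z$. For $\eps>0$ it does, and the direct estimate misses the growth $\sqrt q$, which is the largest power that can be used later. We recover it by a change of unknown in the spirit of Zvonkin \cite{Zvonkin}. Our corrector solves a kinetic equation in which the velocity is an independent variable.

Third, for smooth data a logarithmic Gr\"onwall argument, as in \cite{CaoWu,CLT1}, turns this bound into regularity. Fourth, for rough data we apply Yudovich's argument \cite{Yudovich} to the energy lost in a weak limit. This replaces the missing vertical compactness.

\subsection{Outline}
Sections~\ref{sec:eq} and~\ref{sec:spaces} fix the equations and the function spaces, and Section~\ref{sec:main} contains the main results. The pressure is treated in Section~\ref{sec:pressure}, and the $L^q$-estimates are proved in Section~\ref{sec:nonlin}. Section~\ref{sec:reg} gives the bound $C\sqrt q$ and higher regularity. In Section~\ref{sec:proofs} we prove compactness and deduce the main results.

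\section{The rescaled equations and their limits}\label{sec:eq}

\subsection{Rescaled Navier-Stokes equations}
Throughout, $\eps\in(0,1]$ and $\delta\in[0,\infty)$. The domain is either $\Omega=\IT^3=(\IR/2\mathbb Z)^3$ with the normalized Lebesgue measure, or $\Omega=\IR^3$, in which case $\eps=1$. Points are written $x=(x_H,z)$. We set
\begin{gather*}
W=\eps w,\qquad U=(v,W),\qquad \partial_3=\eps^{-1}\partial_z,\qquad \nabla_\eps=(\nabla_H,\partial_3),\\
\Delta_\delta=\Delta_H+\delta\partial_z^2,\qquad \nabla^\delta=(\nabla_H,\sqrt\delta\,\partial_z).
\end{gather*}
Then $u\cdot\nabla=v\cdot\nabla_H+W\partial_3$, and \eqref{eq:intro} becomes
\begin{equation}\label{eq:NS}
\partial_tU+u\cdot\nabla U-\Delta_\delta U+\nabla_\eps p=0,\qquad \partial_3W=-\dv_Hv,\qquad U(0)=U_0.\tag{NS$_{\eps,\delta}$}
\end{equation}
Initial data are always assumed to satisfy the divergence constraint. On $\IT^3$ the pressure has mean zero.

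Data and solutions are called \emph{smooth} if they belong to $H^k$ for every $k$, continuously in time. Smooth data have a unique maximal smooth solution, which can be continued as long as its $H^3$-norm stays bounded. The proof is the energy method for the Euler equations \cite[Chapter 3]{MB}, in which the viscous term has a favourable sign. Smooth solutions satisfy
\begin{equation}\label{eq:energy}
\norm{U(t)}_{L^2}^2+2\int_0^t\norm{\nabla^\delta U}_{L^2}^2\,ds=\norm{U_0}_{L^2}^2 .
\end{equation}

\subsection{The limit equations}
For the limit $\eps\to0$ we work on $\IT^3$ and impose the \emph{parity condition} of \cite{three}: $v$ is even and $w$ is odd in $z$. It is preserved by \eqref{eq:NS} and corresponds to impermeable, stress-free walls. The primitive equations are
\begin{equation}\label{eq:PE}
\partial_tv+u\cdot\nabla v-\Delta_\delta v+\nabla_Hp=0,\qquad \partial_zp=0,\qquad \dv u=0,\qquad v(0)=v_0.\tag{PE$_\delta$}
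\end{equation}
For $\delta=0$ they have only horizontal viscosity. Their data lie in the space $L^2_{\bar\sigma}$ of all $v_0\in L^2(\IT^3)^2$ which are even in $z$ and satisfy $\dv_H\int v_0\,dz=0$.

A \emph{global weak solution} of \eqref{eq:NS} or \eqref{eq:PE} is a distributional solution, with the transport term in divergence form, such that $U\in C([0,\infty);L^2)$ and $\nabla^\delta U,\,w\in L^2(0,T;L^2)$ for all $T$. In the case of \eqref{eq:PE} we put $U=(v,0)$.

\section{Function spaces}\label{sec:spaces}

We write $\norm{\cdot}_q$ for the norm of $L^q(\Omega)$. The space $L^n_zL^a_H$ consists of the functions whose horizontal $L^a$-norm lies in $L^n$ with respect to $z$. The functions with Gaussian tails form the space
\[
\cY=\Big\{g:\ \norm{g}_{\cY}:=\sup_{q\ge2}q^{-1/2}\norm{g}_q<\infty\Big\},
\]
which contains $L^2\cap L^\infty$. On $\IT^3$, let $\bar g$ be the vertical mean and $\langle g\rangle$ the horizontal mean of $g$. On $\IR^3$ we put $\bar g=\langle g\rangle=0$. In both cases $\tilde g=g-\bar g$.

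\begin{lemma}\label{lem:ineq}
Let $2\le b<\infty$, $a\ge2$ and $\theta\in[0,1]$. Then
\begin{align}
\norm{g}_{L^2_zL^b_H}&\le C_b\norm{g}_2^{2/b}\big(\norm{g}_2+\norm{\nabla_Hg}_2\big)^{1-2/b},\label{eq:lady}\\
\norm{g}_{L^\infty_zL^a_H}^a&\le Ca\norm{g}_{2a-2}^{a-1}\big(\norm{g}_2+\norm{\partial_zg}_2\big),\label{eq:trace}\\
\norm{\tilde g}_3\le C\norm{\partial_zg}_{3/2}^{1/3}\norm{\nabla g}_{3/2}^{2/3},&\qquad
\norm{\tilde g}_{L^\infty_zL^4_H}\le C\norm{\partial_zg}_2^{1/2}\norm{\nabla g}_2^{1/2},\label{eq:thin}\\
\norm{g}_{L^{2/(1-\theta)}_zL^{4/(2-\theta)}_H}&\le C\norm{g}_2^{1-\theta}\norm{g}_{H^1}^\theta.\label{eq:mixed}
\end{align}
The constant $C_b$ is bounded for $b\le4$. The summand $\norm g_2$ can be dropped in \eqref{eq:lady} if $\langle g\rangle=0$, and in \eqref{eq:trace} if $\bar g=0$.
\end{lemma}

\begin{proof}
For \eqref{eq:lady}, integrate the two-dimensional Gagliardo-Nirenberg inequality in $z$. For \eqref{eq:trace}, apply the fundamental theorem of calculus to $z\mapsto\int|g|^a\,dx_H$. The multiplicative Sobolev inequality and Poincar\'e's inequality in $z$ give
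\[
\norm{\tilde g}_{3m/(3-m)}\le C\norm{\partial_zg}_m^{1/3}\norm{\nabla g}_m^{2/3},\qquad m\in\{3/2,2\}.
\]
Together with \eqref{eq:trace} for $a=4$ this proves \eqref{eq:thin}. The case $\theta=1$ of \eqref{eq:mixed} follows, and the other cases follow from it by H\"older's inequality.
\end{proof}

\section{Main results}\label{sec:main}

\begin{theorem}[Global regularity, uniformly in $\delta$]\label{thm:global}
There are absolute constants $c_0,C_0>0$ with the following property. Let $\Omega=\IT^3$, $\eps\in(0,1]$, $\delta\in[0,\infty)$, and let $U_0\in L^3$ satisfy \eqref{eq:small}.
\begin{enumerate}[(a)]
\item If $U_0$ is smooth, then \eqref{eq:NS} has a global smooth solution. With an absolute constant $C$,
\begin{equation}\label{eq:L3bound}
\sup_{t\ge0}\norm{U(t)}_3^3+\int_0^\infty\!\!\int_\Omega|U||\nabla^\delta U|^2\le C\norm{U_0}_3^3\exp\big(C_0\norm{U_0}_2^3\big).
\end{equation}
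\item If $\delta>0$, then the Leray-Hopf solution of \eqref{eq:NS} is unique, and it is smooth for $t>0$.
\item If $\delta=0$ and $U_0\in\cY$, then \eqref{eq:NS} has a global weak solution which satisfies the energy equality \eqref{eq:energy}.
\end{enumerate}
\end{theorem}

\begin{theorem}[The Kato and Serrin theorems without vertical viscosity]\label{thm:KS}
Let $\Omega=\IR^3$ or $\Omega=\IT^3$, let $\eps=1$ and $\delta\ge0$, and let $U_0$ be smooth.
\begin{enumerate}[(a)]
\item There is an absolute constant $c>0$ such that \eqref{eq:NS} has a global smooth solution whenever $\norm{U_0}_3\le c$.
\item If a smooth solution on $[0,T)$, $T<\infty$, satisfies
\begin{equation}\label{eq:serrin}
U\in L^s(0,T;L^r(\Omega)),\qquad \tfrac2s+\tfrac3r=1,\qquad 3<r\le\infty,
\end{equation}
then it extends smoothly beyond $T$.
\end{enumerate}
\end{theorem}

\begin{remark}
For fixed $\delta>0$, and with $c$ depending on $\delta$, Theorem~\ref{thm:KS} is classical. The new points are the case $\delta=0$ and the uniformity of $c$. For example, part (a) applies to $U_0=(A(z)\nabla_H^\perp\varphi(x_H),0)$ whenever $\norm A_{L^3}$ is small. Here $\norm{A}_{H^{1/2}}$ and $\norm{A}_{L^\infty}$ may be arbitrarily large, so the Reynolds number may be arbitrarily large in thin horizontal layers.
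\end{remark}

\begin{theorem}[The three limits for rough data]\label{thm:limits}
Let $\Omega=\IT^3$, $\eps_n\to0$, and $0<\delta_n\to\delta\in[0,\infty]$. Let $U_0^n$ be data for $(\mathrm{NS}_{\eps_n,\delta_n})$ which satisfy the parity condition, are bounded in $\cY$, and converge to $(v_0,0)$ in $L^2$. For large $n$, the Leray-Hopf solution $U_n$ is unique, and it is smooth for $t>0$. Moreover, the following holds for all $T<\infty$.
\begin{enumerate}[(a)]
\item If $\delta<\infty$, then along a subsequence $U_n\to(v,0)$ in $C([0,T];L^2)$ and $\nabla_HU_n\to\nabla_H(v,0)$ in $L^2(0,T;L^2)$. The limit $v\in L^\infty(0,T;\cY)$ is a global weak solution of \eqref{eq:PE} and satisfies \eqref{eq:energy}.
\item If $\delta=0$, then in addition $\delta_n\int_0^T\norm{\partial_zU_n}_2^2\,dt\to0$ along this subsequence.
\item If $\delta=\infty$, then $U_n\to(v,0)$ in $L^2(0,T;L^2)$, where $v$ is the Leray solution of the $2D$ Navier-Stokes equations with datum $\bar v_0$.
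\end{enumerate}
\end{theorem}

Let $(e_k)$ be a real orthonormal basis of $L^2_{\bar\sigma}$ made of uniformly bounded trigonometric functions.

\begin{corollary}[Weak solutions without vertical regularity]\label{cor:weak}
The primitive equations with only horizontal viscosity have a global weak solution satisfying \eqref{eq:energy} for every $v_0\in L^2_{\bar\sigma}\cap\cY$. If $\sum_kc_ke_k\in L^2_{\bar\sigma}$ is arbitrary, then this applies to $v_0=\sum_k\pm c_ke_k$ for almost every choice of independent uniform signs.
\end{corollary}

\begin{remark}[Comparison with \cite{three,LTY}]
In these works the admissible range of $\eps$ depends on Sobolev norms of the data, and each regime for $\delta$ is treated separately. Condition \eqref{eq:small} is explicit and is the same in all regimes. On the other hand, they obtain rates of convergence, which Theorem~\ref{thm:limits} does not provide. We also do not prove uniqueness for rough data when $\delta=0$, or existence for every $L^2$-datum. Random signs as in Corollary~\ref{cor:weak} do not improve Sobolev regularity; compare \cite{BT} for this type of randomization.
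\end{remark}

\section{Pressure estimates}\label{sec:pressure}

In Sections~\ref{sec:pressure}--\ref{sec:reg}, $U$ is a smooth solution of \eqref{eq:NS} on $[0,T)$. Unless stated otherwise, constants do not depend on $\eps$ or $\delta$.

\begin{lemma}\label{lem:pressure}
There is a horizontal vector field $G$ such that
\begin{equation}\label{eq:G}
\partial_3(p+W^2)=\dv_H(G-2Wv),\qquad \partial_tW-\Delta_\delta W=\dv_H(Wv-G),
\end{equation}
and such that $\Pi=(p,G)$ satisfies, for $1<m<\infty$,
\begin{equation}\label{eq:Pi}
\norm{\Pi}_m\le C_m\norm{U}_{2m}^2,\qquad \norm{\nabla_\eps\Pi}_m\le C_m\big\Vert|U||\nabla_HU|\big\Vert_m .
\end{equation}
Moreover, $\norm{\bar p}_3\le C\norm{U}_3\norm{\nabla_HU}_2$.
\end{lemma}

\begin{proof}
Let $L=\Delta_H+\partial_3^2$. The operators $\nabla_\eps^2L^{-1}$ are bounded on $L^m$ uniformly in $\eps$. Indeed, multiplier norms on $L^m(\IR^3)$ are invariant under dilations of $z$, and they transfer to the torus \cite[Section 4.3]{Grafakos}. Taking the divergence of \eqref{eq:NS} gives
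\begin{equation}\label{eq:poisson}
-Lp=\dv_H\dv_H(v\otimes v)+2\partial_3\dv_H(Wv)+\partial_3^2W^2 .
\end{equation}
Since $\partial_3W^2=-2W\dv_Hv$, the right hand side equals
\[
\dv_H\dv_H(v\otimes v)+2\partial_3(v\cdot\nabla_HW).
\]
The two forms give the two bounds in \eqref{eq:Pi} for $p$. Put
\[
G=L^{-1}\big(\partial_3\nabla_HW^2-\partial_3\dv_H(v\otimes v)+2\Delta_H(Wv)\big).
\]
Each term contains a horizontal derivative, which may be left on the product. This gives \eqref{eq:Pi} for $G$. The first identity in \eqref{eq:G} follows from \eqref{eq:poisson}. The second one follows by inserting the first into
\[
\partial_tW+\dv_H(Wv)+\partial_3(W^2+p)=\Delta_\delta W.
\]
Finally, on $\IT^3$ we have $-\Delta_H\bar p=\dv_H\overline{\dv_H(v\otimes v)}$. The embedding $W^{1,6/5}(\IT^2)\hookrightarrow L^3(\IT^2)$ yields
\[
\norm{\bar p}_3\le C\norm{\dv_H(v\otimes v)}_{6/5}\le C\norm U_3\norm{\nabla_HU}_2 .\qedhere
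\]
\end{proof}

\section{Non-linear estimates}\label{sec:nonlin}

\subsection{Estimates in $L^3$}
Set
\[
Y=\norm U_3^3,\qquad D^2=\int_\Omega|U||\nabla_HU|^2,\qquad f=|U|^{3/2},\qquad g=|W|^{1/2}W.
\]
Then $\norm g_2\le\norm f_2=Y^{1/2}$. Using $\partial_3W=-\dv_Hv$, we also have
\begin{equation}\label{eq:fg}
\norm{\nabla_Hf}_2+\norm{\nabla_\eps g}_2\le CD .
\end{equation}
We test \eqref{eq:NS} with $|U|U$ and integrate by parts in the horizontal pressure term, but not in the vertical one. This gives
\begin{equation}\label{eq:L3}
\tfrac13Y'+\int_\Omega|U||\nabla^\delta U|^2\le C(I_1+I_2),\qquad I_1=D\big\Vert p|U|^{1/2}\big\Vert_2,\qquad I_2=\int_\Omega|\partial_3p||W||U| .
\end{equation}

\begin{proposition}\label{prop:L3}
If $\Omega=\IT^3$ and \eqref{eq:small} holds, then \eqref{eq:L3bound} holds on $[0,T)$. If $\Omega=\IR^3$ and $\norm{U_0}_3\le c$, then it holds without the exponential factor.
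\end{proposition}

\begin{proof}
On $\IT^3$, the mean $\kappa=\langle W\rangle$ is independent of $z$ and $t$, and $|\kappa|\le\norm{U_0}_2\le\norm{U_0}_3$. The field $U(t,x_H,z+\kappa t/\eps)-(0,0,\kappa)$ is again a solution. By \eqref{eq:energy}, passing to it changes only the absolute constants in \eqref{eq:small} and \eqref{eq:L3bound}. So we may assume $\langle W\rangle=0$. Put $N=\norm{\nabla_HU}_2$.

\emph{Step 1 (the term $I_1$).} By \eqref{eq:Pi} and \eqref{eq:thin},
\[
\norm{\nabla_\eps p}_{3/2}\le CY^{1/6}D,\qquad \norm{\tilde p}_3\le C\eps^{1/3}Y^{1/6}D .
\]
Together with the bound for $\bar p$ this gives
\[
I_1\le DY^{1/6}\norm p_3\le C\eps^{1/3}Y^{1/3}D^2+CNY^{1/2}D .
\]

\emph{Step 2 (the term $I_2$).} We have $I_2\le CY^{1/6}D\norm{WU}_3$. Since $|U|\le\langle f\rangle^{2/3}+|f-\langle f\rangle|^{2/3}$, inequality \eqref{eq:lady} gives
\[
\norm{WU}_3\le\norm{W}_{L^\infty_zL^3_H}Y^{1/3}+C\norm{W}_{L^\infty_zL^6_H}Y^{1/6}D^{1/3}.
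\]
The first summand occurs only on $\IT^3$. There $\norm W_{L^\infty_zL^3_H}\le C\norm W_{H^1}\le CN$, because $\langle W\rangle=0$. By \eqref{eq:thin} and \eqref{eq:fg},
\[
\norm{W}_{L^\infty_zL^6_H}=\norm g_{L^\infty_zL^4_H}^{2/3}\le CX+C\eps^{1/3}D^{2/3},\qquad X:=\norm{\bar g}_4^{2/3}.
\]
Minkowski's inequality and \eqref{eq:lady} give $X^3\le\norm{W}_{L^2_zL^6_H}^3\le C\norm{U_0}_2N^2$. Hence
\[
I_2\le CNY^{1/2}D+CXY^{1/3}D^{4/3}+C\eps^{1/3}Y^{1/3}D^2 .
\]

\emph{Step 3.} As long as $\eps Y$ stays below an absolute constant, Young's inequality gives
\[
Y'+\int_\Omega|U||\nabla^\delta U|^2\le C(1+\norm{U_0}_2)N^2Y .
\]
Since $\int_0^TN^2\,dt\le\norm{U_0}_2^2$, Gr\"onwall's inequality and a continuity argument prove the claim on $\IT^3$. On $\IR^3$ the terms containing $N$ or $X$ are absent, so the right hand side can be replaced by zero.
\end{proof}

\begin{proposition}\label{prop:serrin}
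If $T<\infty$ and \eqref{eq:serrin} holds, then $\sup_{t<T}Y+\int_0^TD^2\,dt<\infty$.
\end{proposition}

\begin{proof}
Let $\theta=3/r\in[0,1)$ and $1/m_\pm=1/2\pm1/(2r)$. By \eqref{eq:Pi},
\[
\norm p_{m_+}\le C\norm U_r^{1/2}Y^{1/2},\qquad \norm{\nabla_\eps p}_{m_+}\le C\norm U_r^{1/2}D .
\]
The Gagliardo-Nirenberg inequality gives $\norm p_{m_-}\le C\norm U_r^{1/2}Y^{(1-\theta)/2}D^\theta$. Therefore
\[
I_1\le C\norm U_rY^{(1-\theta)/2}D^{1+\theta}.
\]
With $1/m=1/2-1/r$ we have $I_2\le C\norm U_rD\,\big\Vert|g|^{2/3}f^{1/3}\big\Vert_m$. By H\"older's inequality, \eqref{eq:mixed}, \eqref{eq:lady} and \eqref{eq:fg},
\[
\big\Vert|g|^{2/3}f^{1/3}\big\Vert_m\le\norm g_{L_z^{2/(1-\theta)}L_H^{4/(2-\theta)}}^{2/3}\norm f_{L^2_zL_H^{2/(1-\theta)}}^{1/3}\le CY^{(1-\theta)/2}(Y^{1/2}+D)^\theta .
\]
As $s=2/(1-\theta)$, we obtain $Y'+D^2\le C(1+\norm U_r^s)Y$ from \eqref{eq:L3}.
\end{proof}

\subsection{Estimates in $L^q$}
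From now until the end of Section~\ref{sec:reg} we assume that $T<\infty$ and
\begin{equation}\label{eq:M}
\norm{U_0}_\cY+\sup_{t<T}Y(t)+\int_0^TD^2\,dt\le M .
\end{equation}
Constants may depend on $M$ and $T$.

\begin{proposition}\label{prop:Lq}
We have $\int_0^T\norm{|U||\nabla_HU|}_2^2\,dt\le C$, and $\sup_{t<T}\norm{U}_q\le C_q$ for every $q\in[2,\infty)$. In particular, $\Pi$ and $p+W^2$ are bounded in $L^2(0,T;H^1)$, and $\nabla_\eps p$ is bounded in $L^2(0,T;L^2)$.
\end{proposition}

\begin{proof}
\emph{Step 1 ($q=4$).} Let $A=\norm U_4^2$ and $B=\norm{|U||\nabla_HU|}_2$. By \eqref{eq:Pi}, $\norm p_2\le CA$ and $\norm{\nabla_\eps p}_2\le CB$. Testing with $|U|^2U$ gives
\[
\tfrac14(A^2)'+B^2\le CB\big(\norm{pU}_2+\norm{W|U|^2}_2\big).
\]
By \eqref{eq:mixed} with $\theta=2/3$ and by \eqref{eq:lady},
\begin{align*}
\norm{pU}_2&\le\norm U_{L^3_zL^6_H}\norm p_{L^6_zL^3_H}\le C\norm U_{L^3_zL^6_H}A^{1/3}(A+B)^{2/3},\\
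\norm{W|U|^2}_2&\le\norm W_{L^\infty_zL^6_H}\norm{|U|^2}_{L^2_zL^3_H}\le C\norm W_{L^\infty_zL^6_H}A^{2/3}(A+B)^{1/3}.
\end{align*}
Young's inequality yields
\[
(A^2)'+B^2\le C\big(1+\norm U_{L^3_zL^6_H}^6+\norm W_{L^\infty_zL^6_H}^3\big)A^2 .
\]
The bracket equals $1+\norm f_{L^2_zL^4_H}^4+\norm g_{L^\infty_zL^4_H}^2\le C(1+D^2)$, which is integrable by \eqref{eq:M}. This proves all assertions except the $L^q$-bounds for $q>4$.

\emph{Step 2 ($q=6$).} For $q>4$ we estimate $v$ and $W$ separately. We test the equation for $v$ with $|v|^{q-2}v$, and the second equation in \eqref{eq:G} with $|W|^{q-2}W$. The term $\dv_H(Wv)$ does not contribute, since it produces a multiple of
\[
\int|W|^q\dv_Hv=-\int|W|^q\partial_3W=0.
\]
Thus, for $F=v$ and for $F=W$, the function $\phi=|F|^{q/2}$ satisfies
\begin{equation}\label{eq:Lq}
\frac{d}{dt}\norm\phi_2^2+\norm{\nabla_H\phi}_2^2\le C_q\int_\Omega|\Pi|^2|F|^{q-2}.
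\end{equation}
Since $\Pi$ is bounded in $L^2(0,T;L^6)$, the case $q=6$ follows.

\emph{Step 3 (larger $q$).} Suppose that $U$ is bounded in $L^\infty(0,T;L^{2m})$ for some $m\ge3$, and let $q>2m$. Put
\[
a_0=\frac m2+1,\qquad \sigma=\frac2{a_0}\Big(1-\frac mq\Big),\qquad \frac1a=\frac1q+\frac\sigma2,\qquad \frac2a+\frac{q-2}b=1 .
\]
Then $2<a<q<b<\infty$. By \eqref{eq:Pi} and \eqref{eq:trace}, $\norm\Pi_m\le C$ and $\norm\Pi_{L^\infty_zL^{a_0}_H}\le C\norm\Pi_{H^1}^{1/a_0}$. Interpolation gives $\norm\Pi_{L^q_zL^a_H}^2\le C\norm\Pi_{H^1}^\sigma$. Applying \eqref{eq:lady} to $\phi$, we find
\[
\int|\Pi|^2|F|^{q-2}\le\norm\Pi_{L^q_zL^a_H}^2\norm F_{L^q_zL^b_H}^{q-2}\le C\norm\Pi_{H^1}^\sigma\norm\phi_2^{2-4/a}\big(\norm\phi_2+\norm{\nabla_H\phi}_2\big)^{2\sigma}.
\]
If $\sigma\le2/3$, then \eqref{eq:Lq} and Young's inequality give
\[
\tfrac{d}{dt}\norm\phi_2^2\le C(1+\norm\Pi_{H^1}^2)(1+\norm\phi_2^2).
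\]
For $m=3$ the condition $\sigma\le2/3$ allows $q=18$. For $m=9$ it allows every $q>18$.
\end{proof}

\section{Additional regularity}\label{sec:reg}

\subsection{The vertical velocity}

\begin{lemma}\label{lem:W}
We have $\int_0^T\norm W_\infty^4\,dt\le C$.
\end{lemma}

\begin{proof}
Let $\tau_h$ be the horizontal translation by $h$. The horizontal heat kernel gives
\[
\norm{(\tau_h-1)\nabla_H^je^{t\Delta_\delta}}_{L^{18}\to L^{18}}\le C|h|^{1/3}t^{-1/6-j/2},\qquad j=0,1 .
\]
By Proposition~\ref{prop:Lq}, $Wv-G$ is bounded in $L^\infty(0,T;L^{18})$. Duhamel's formula for \eqref{eq:G} therefore yields $\norm{\tau_hW-W}_{18}\le C|h|^{1/3}t^{-1/6}$. By \eqref{eq:trace} with $a=10$,
\[
\norm{\tau_hW-W}_{L^\infty_zL^{10}_H}\le C|h|^{3/10}t^{-3/20}\norm W_{H^1}^{1/10},\qquad \norm W_{L^\infty_zL^{10}_H}\le C\norm W_{H^1}^{1/10}.
\]
In two dimensions $B^{3/10}_{10,\infty}\hookrightarrow L^\infty$. Hence $\norm W_\infty^4\le Ct^{-3/5}\norm W_{H^1}^{2/5}$. Now $W$ is bounded in $L^2(0,T;H^1)$ by \eqref{eq:energy} and the divergence constraint, and $t^{-3/5}\in L^{5/4}(0,T)$. H\"older's inequality completes the proof.
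\end{proof}

\subsection{Gaussian integrability of the horizontal velocity}

\begin{proposition}\label{prop:gauss}
We have $\sup_{t<T}\norm{v(t)}_\cY\le C$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:Lq} it suffices to prove $\norm v_q\le C\sqrt q$ for large $q$. In this proof the constants do not depend on $q$. Put
\[
K=q^{6/5},\qquad P=K^{3/100}=q^{0.036},\qquad \lambda=q^{9/10},\qquad R=q^{5/4}.
\]

\emph{Step 1 (splitting of the pressure).} Let $S_K$ be a smooth Fourier cut-off to frequencies of length at most $K$. Write $p=p_\flat+p_\sharp$, where
\[
p_\flat=S_K(p+W^2),\qquad p_\sharp=h-W^2,\qquad h=(1-S_K)(p+W^2).
\]
By \eqref{eq:G} we have $\partial_3p_\flat=\dv_HG_\flat$ with $G_\flat=S_K(G-2Wv)$. Proposition~\ref{prop:Lq} bounds $p+W^2$ and $G-2Wv$ in $L^\infty(0,T;L^{100})$. Bernstein's inequality gives
\begin{equation}\label{eq:flat}
\norm{p_\flat}_\infty+\norm{G_\flat}_\infty\le CP,\qquad \norm{\nabla_Hp_\flat}_\infty+\norm{\nabla_HG_\flat}_\infty\le CKP .
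\end{equation}
Moreover, $\norm h_2+\norm h_{42}\le C$ and $\norm h_2\le CK^{-1}\norm{p+W^2}_{H^1}$. By interpolation $\norm h_6^3\le C\norm h_2^{9/10}$, so \eqref{eq:trace} with $a=4$ gives
\begin{equation}\label{eq:sharp}
\int_0^T\norm h_{L^\infty_zL^4_H}^4\,dt\le CK^{-9/10}\int_0^T\norm{p+W^2}_{H^1}^{19/10}\,dt\le\frac Cq .
\end{equation}

\emph{Step 2 (the corrector).} Fix $\chi\in C_c^\infty(\IR^2;[0,1])$ with $\chi=1$ on the unit disc and $\chi=0$ outside the disc of radius $2$. For $\xi\in\IR^2$ define
\[
\Phi(t,x,\xi)=-\chi(\xi/R)\int_0^te^{-\lambda\tau}\big[e^{\tau\Delta_\delta}\nabla_Hp_\flat(t-\tau)\big](x_H-\tau\xi,z)\,d\tau .
\]
Then $\Phi(0)=0$, and
\begin{equation}\label{eq:kinetic}
(\partial_t+\xi\cdot\nabla_H-\Delta_\delta+\lambda)\Phi=-\chi(\xi/R)\nabla_Hp_\flat .
\end{equation}
A derivative $\partial_\xi$ acts on the integrand as $-\tau\nabla_H$. On $L^\infty$, each derivative $\nabla^\delta$ falling on $e^{\tau\Delta_\delta}$ costs $C\tau^{-1/2}$, uniformly in $\delta$. Since $R\ge\lambda$, derivatives of the cut-off give smaller terms. Thus \eqref{eq:flat} implies
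\begin{gather*}
|\partial_\xi^j\Phi|\le CP\lambda^{-(j+1)/2}\quad(j=0,1,2),\qquad |\nabla^\delta\partial_\xi\Phi|\le CP\lambda^{-1/2},\\
|\nabla^\delta\Phi|+|\partial_3\Phi|\le CP\int_0^\infty e^{-\lambda\tau}\min(\tau^{-1},K\tau^{-1/2})\,d\tau\le CP\log q .
\end{gather*}
For $\partial_3\Phi$ we used $\partial_3p_\flat=\dv_HG_\flat$. By the choice of the parameters, for large $q$,
\begin{equation}\label{eq:Phi}
\begin{gathered}
|\Phi|+|\partial_\xi\Phi|+|\nabla^\delta\partial_\xi\Phi|\le\tfrac12,\qquad |\xi||\partial_\xi^2\Phi|\le Cq^{-1/20},\qquad |\nabla_Hp_\flat|\le R,\\
\lambda|\Phi|+|\partial_\xi\Phi||\nabla_Hp_\flat|+|\nabla^\delta\Phi|+|\partial_3\Phi|\le C\sqrt q .
\end{gathered}
\end{equation}

\emph{Step 3 (the new unknown).} Let $\cL=\partial_t+u\cdot\nabla-\Delta_\delta$, so that $\cL v=-\nabla_Hp$. Define
\[
y=v-\Phi(t,x,v).
\]
Below, the derivatives of $\Phi$ are partial derivatives evaluated at $\xi=v(t,x)$. The chain rule and \eqref{eq:kinetic} give
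\[
\cL y=-(I-\partial_\xi\Phi)\nabla_Hp_\sharp+Q,
\]
where
\begin{align*}
Q={}&-(1-\chi(v/R))\nabla_Hp_\flat+\partial_\xi\Phi\,\nabla_Hp_\flat+\lambda\Phi-W\partial_3\Phi\\
&+2\nabla^\delta\partial_\xi\Phi\cdot\nabla^\delta v+\partial_\xi^2\Phi(\nabla^\delta v,\nabla^\delta v).
\end{align*}
The point of the construction is that the term $v\cdot\nabla_H\Phi$ has cancelled.

Put $\rho=|y|^2$ and $E=\{\rho>q\}$. Since $|y-v|\le1/2$, Chebyshev's inequality gives $|E|\le C$ at each time. On $E$ we have $|y|/2\le|v|\le2|y|$, and \eqref{eq:Phi} gives
\[
|\nabla^\delta v|\le2|\nabla^\delta y|+C|y|.
\]
The first term of $Q$ vanishes unless $|v|\ge R$, so it is bounded by $|v|$. Using \eqref{eq:Phi} for the other terms, we obtain on $E$, for large $q$,
\begin{equation}\label{eq:Q}
\begin{gathered}
|y||Q|\le C(1+\norm W_\infty)\rho+\tfrac14|\nabla^\delta y|^2,\\
|y|\,\big|\nabla_H[\partial_\xi\Phi(t,x,v)]\big|\le C(|y|+|\nabla_Hy|).
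\end{gathered}
\end{equation}

\emph{Step 4 (the energy estimate).} Let $\Theta=\Theta(\rho)=(\rho-q)_+^{q/2}$. Distinguishing between $\rho\le2q$ and $\rho>2q$, one checks that
\begin{equation}\label{eq:Theta}
\Theta'+\rho\Theta'+\rho\Theta''\le Cq\big(\Theta+q^{q/2}\mathbf 1_E\big).
\end{equation}
We have
\[
\cL\Theta=2\Theta'y\cdot\cL y-\cD,\qquad \cD=2\Theta'|\nabla^\delta y|^2+\Theta''|\nabla^\delta\rho|^2 .
\]
In the term with $p_\sharp$ we integrate by parts horizontally. By \eqref{eq:Q}, its integral is at most
\[
C\int|p_\sharp|\big(\Theta''|y||\nabla_H\rho|+\Theta'|\nabla_Hy|+\Theta'|y|\big)\le\frac14\int\cD+C\int\big(p_\sharp^2(\rho\Theta''+\Theta')+\rho\Theta'\big).
\]
Together with \eqref{eq:Q} and \eqref{eq:Theta} this yields
\[
\frac d{dt}\int\Theta+\frac12\int\cD\le Cq\int\big(1+\norm W_\infty^4+h^2\big)\big(\Theta+q^{q/2}\mathbf 1_E\big).
\]
The function $\phi=\Theta^{1/2}$ satisfies $|\nabla_H\phi|^2\le\cD$. So by \eqref{eq:lady},
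\[
Cq\int h^2\Theta\le Cq\norm h_{L^\infty_zL^4_H}^2\norm\phi_{L^2_zL^4_H}^2\le\frac12\int\cD+C\big(1+q^2\norm h_{L^\infty_zL^4_H}^4\big)\int\Theta .
\]
Recalling that $|E|+\norm h_2\le C$, we arrive at
\[
\frac d{dt}\int\Theta\le Cq\big(1+\norm W_\infty^4+q\norm h_{L^\infty_zL^4_H}^4\big)\Big(\int\Theta+q^{q/2}\Big).
\]
The first bracket has bounded time integral by Lemma~\ref{lem:W} and \eqref{eq:sharp}. Since $y(0)=v_0$, we get
\[
\int\Theta\le e^{Cq}\big(\norm{v_0}_q^q+q^{q/2}\big)\le(C\sqrt q)^q .
\]
Finally, $|v|\le2\Theta^{1/q}$ wherever $|v|\ge4\sqrt q$. Thus $\norm v_q^q\le2^q\int\Theta+(4\sqrt q)^{q-2}\norm v_2^2$, which proves the claim.
\end{proof}

\subsection{Preservation of Sobolev regularity}

\begin{proposition}\label{prop:cont}
Under assumption \eqref{eq:M}, the solution extends smoothly beyond $T$.
\end{proposition}

\begin{proof}
Here the constants may also depend on $\eps$ and on Sobolev norms of $U_0$.

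\emph{Step 1 (one vertical derivative).} The field $Z=\partial_zU$ satisfies
\[
\cL Z+\nabla_\eps\partial_zp=-\partial_zv\cdot\nabla_HU+(\dv_Hv)Z .
\]
Test with $Z$, integrate by parts horizontally on the right, and use Young's inequality. With $\zeta=e+\norm Z_2^2$ this gives
\[
\zeta'+\norm{\nabla_HZ}_2^2\le C\norm W_\infty^2\zeta+C\int|v|^2|Z|^2 .
\]
At each time choose $a=4\log\zeta$. Proposition~\ref{prop:gauss} and \eqref{eq:trace} give $\norm v_{L^\infty_zL^a_H}\le C\sqrt a\,\zeta^{1/(2a)}\le C\sqrt a$. By \eqref{eq:lady} with $b=2a/(a-2)\le4$,
\[
C\int|v|^2|Z|^2\le Ca\,\zeta^{1-2/a}\big(\zeta+\norm{\nabla_HZ}_2^2\big)^{2/a}\le\tfrac12\norm{\nabla_HZ}_2^2+Ca\zeta .
\]
Hence
\[
\zeta'+\tfrac12\norm{\nabla_HZ}_2^2\le C(\norm W_\infty^2+\log\zeta)\zeta.
\]
So $\zeta$ is bounded and $\nabla_HZ\in L^2(0,T;L^2)$. In particular $\nabla_HU\in L^2(0,T;L^\infty_zL^2_H)$.

\emph{Step 2 (all derivatives).} Let $N_k=\norm U_{H^k}$ and $M_k=N_k+\norm{\nabla_HU}_{H^k}$. Each entry of $\nabla w$ is a linear combination of entries of $\nabla_HU$. Hence, for $|\alpha|=k\ge1$, the commutator $[\partial^\alpha,u\cdot\nabla]U$ is a sum of products of entries of $\partial^\mu\nabla_HU$ and $\partial^\nu U$, where $|\mu|\le k-1$ and $|\mu|+|\nu|=k$. Tested with $\partial^\alpha U$, such a product is bounded by
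\[
C\norm{\partial^\mu\nabla_HU}_{L^\infty_zL^2_H}(N_{|\nu|}M_{|\nu|})^{1/2}(N_kM_k)^{1/2}.
\]
For $k=1$ this is at most $C\norm{\nabla_HU}_{L^\infty_zL^2_H}N_1M_1$. For $k\ge2$ it is at most $CM_{k-1}N_kM_k$ if $|\mu|\le k-2$, and at most $C(N_1M_1)^{1/2}N_k^{1/2}M_k^{3/2}$ if $|\mu|=k-1$. By the inequalities of Young and Gr\"onwall and induction on $k$, we get $N_k\in L^\infty(0,T)$ and $M_k\in L^2(0,T)$ for all $k$.
\end{proof}

\section{Compactness and proof of the main results}\label{sec:proofs}

\subsection{Compactness without vertical regularity}

\begin{proposition}\label{prop:compact}
Let $\Omega=\IT^3$, $T<\infty$, $\eps_n\to\eps\in[0,1]$ and $\delta_n\to\delta\in[0,\infty)$. Let $U_n=(v_n,W_n)$ be weak solutions of $(\mathrm{NS}_{\eps_n,\delta_n})$ which satisfy \eqref{eq:energy}, with $U_n(0)\to U_0$ in $L^2$ and
\begin{equation}\label{eq:unif}
\sup_{t\le T}\big(\norm{v_n}_\cY+\norm{U_n}_4\big)+\norm{\nabla_{\eps_n}p_n}_{L^2(0,T;L^2)}\le C .
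\end{equation}
If $\eps=0$, assume also the parity condition and $U_0=(v_0,0)$. Then, along a subsequence, $U_n\to U$ in $C([0,T];L^2)$, $\nabla_HU_n\to\nabla_HU$ in $L^2(0,T;L^2)$, and
\[
\delta_n\int_0^T\norm{\partial_zU_n}_2^2\,dt\to\delta\int_0^T\norm{\partial_zU}_2^2\,dt,
\]
where the right hand side means zero if $\delta=0$. The limit satisfies \eqref{eq:energy}. It is a weak solution of \eqref{eq:NS} if $\eps>0$, and of \eqref{eq:PE} if $\eps=0$.
\end{proposition}

\begin{proof}
\emph{Step 1 (the weak limit).} The functions $w_n=W_n/\eps_n$ and $\partial_zw_n=-\dv_Hv_n$ are bounded in $L^2(0,T;L^2)$. For $\eps=0$ this uses the parity condition. Hence $\partial_tU_n$ is bounded in $L^2(0,T;H^{-2})$. Along a subsequence, $U_n\to U=(v,W)$ in $C_w([0,T];L^2)$, and $\nabla_HU_n$, $w_n$ and $\nabla_{\eps_n}p_n$ converge weakly in $L^2(0,T;L^2)$ to $\nabla_HU$, $w$ and some $\pi$. We have $W=\eps w$, and $U$ inherits the first two bounds in \eqref{eq:unif}.

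Denote by a subscript $\eta$ the convolution in $z$ with an even mollifier at scale $\eta$. By the Aubin-Lions lemma, $W_n\to W$ and $(U_n)_\eta\to U_\eta$ strongly in $L^2(0,T;L^2)$. For a test function $\varphi$, the $L^2$-norm of $w_n\varphi-(w_n\varphi)_\eta$ is at most $C\eta$. It follows that $w_nU_n\to wU$ in distributions.

Put $V_n=v_n-v$. After a further extraction, $V_n\otimes V_n\rightharpoonup\Sigma$ in $L^2(0,T;L^2)$. Therefore
\begin{equation}\label{eq:defect}
\partial_tU+\dv_H(U\otimes v)+\partial_z(wU)-\Delta_\delta U+\pi=-(\dv_H\Sigma,0).
\end{equation}
If $\eps>0$, then $\pi=\nabla_\eps p$. If $\eps=0$, then $W=0$, and the horizontal part of $\pi$ is $\nabla_Hp$ with $\partial_zp=0$. In both cases $\int\pi_\eta\cdot U_\eta=0$.

\emph{Step 2 (energy balance of the limit).} We have $U_\eta\in L^2(0,T;H^1)$ and $\partial_tU_\eta\in L^2(0,T;H^{-1})$. So we may mollify \eqref{eq:defect} and test with $U_\eta$. Only the vertical transport term needs comment. We use a commutator estimate of DiPerna-Lions type \cite{DL}:
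\[
\norm{(wU)_\eta-wU_\eta}_{4/3}\le C\eta\norm{\partial_zw}_2\norm U_4 .
\]
Since $\eta\partial_zU_\eta\to0$ in $L^2(0,T;L^4)$, we obtain
\[
\iint(wU)_\eta\cdot\partial_zU_\eta=-\frac12\iint\partial_zw\,|U_\eta|^2+o(1)\longrightarrow\frac12\iint|U|^2\dv_Hv .
\]
This cancels the limit $-\frac12\iint|U|^2\dv_Hv$ of the horizontal transport term. Hence, for all $t\in[0,T]$,
\begin{equation}\label{eq:balance}
\tfrac12\norm{U(t)}_2^2+\int_0^t\norm{\nabla^\delta U}_2^2=\tfrac12\norm{U_0}_2^2+\int_0^t\!\!\int\Sigma:\nabla_Hv .
\end{equation}

\emph{Step 3 (the defect vanishes).} Put
\[
Z_n=U_n-U,\qquad d_n(t)=\int_0^t\big(\delta_n\norm{\partial_zU_n}_2^2-\delta\norm{\partial_zU}_2^2\big).
\]
By weak lower semicontinuity, $\liminf d_n(t)\ge0$. Subtract \eqref{eq:balance} from the energy equality for $U_n$. For each fixed $t$, weak convergence gives
\begin{align*}
\tfrac12\norm{Z_n(t)}_2^2+\int_0^t\norm{\nabla_HZ_n}_2^2+d_n(t)&=\int_0^t\!\!\int\dv_H(V_n\otimes V_n)\cdot v+o(1)\\
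&\le\frac12\int_0^t\norm{\nabla_HZ_n}_2^2+C\int_0^t\!\!\int|v|^2|V_n|^2+o(1).
\end{align*}
For $q>4$, by \eqref{eq:unif},
\[
\int|v|^2|V_n|^2\le\norm v_q^2\norm{V_n}_2^{2-8/q}\norm{V_n}_4^{8/q}\le Cq\norm{Z_n}_2^{2-8/q}.
\]
By Fatou's lemma, the bounded function $\omega(t)=\limsup_n\norm{Z_n(t)}_2^2$ satisfies
\[
\omega(t)\le Cq\int_0^t\omega(s)^{1-4/q}\,ds,\qquad\text{and hence}\qquad \omega(t)\le(4Ct)^{q/4}.
\]
Letting $q\to\infty$ gives $\omega=0$ on $[0,1/(8C)]$. Repeating the argument gives $\omega=0$ on $[0,T]$.

Consequently $\Sigma=0$, $\nabla_HZ_n\to0$ in $L^2(0,T;L^2)$, and $d_n(T)\to0$. Now \eqref{eq:defect} is the required equation, and \eqref{eq:balance} is \eqref{eq:energy}. In particular $U\in C([0,T];L^2)$. The monotone functions $\norm{U_n(t)}_2$ converge pointwise to a continuous limit, and hence uniformly. With the convergence in $C_w([0,T];L^2)$ this gives convergence in $C([0,T];L^2)$.
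\end{proof}

\subsection{Global regularity}

\begin{proof}[Proof of Theorems~\ref{thm:global} and~\ref{thm:KS}]
Suppose that a smooth solution has a finite maximal existence time $T$. Under the hypotheses of Theorem~\ref{thm:global}~(a) or Theorem~\ref{thm:KS}~(a), Proposition~\ref{prop:L3} gives \eqref{eq:M} for some $M$. Note that on $\IT^3$ smallness in $L^3$ implies \eqref{eq:small}. Under \eqref{eq:serrin}, Proposition~\ref{prop:serrin} gives \eqref{eq:M}. In each case Proposition~\ref{prop:cont} yields a contradiction. This proves Theorem~\ref{thm:global}~(a) and Theorem~\ref{thm:KS}.

For parts (b) and (c) of Theorem~\ref{thm:global}, mollify $U_0$ with a non-negative kernel. This preserves the divergence constraint and does not increase any $L^q$-norm. So we obtain global smooth solutions which satisfy \eqref{eq:L3bound} uniformly.

If $\delta>0$, a subsequence converges to a Leray-Hopf solution $U$. By \eqref{eq:L3bound}, $|U|^{3/2}\in L^2(0,T;H^1)$, and hence $U\in L^3(0,T;L^9)$. By the classical theorem of Ladyzhenskaya, Prodi and Serrin, a Leray-Hopf solution in this class satisfies the energy equality, is the only Leray-Hopf solution with its datum, and is smooth for $t>0$, see \cite{Serrin} and \cite[Chapter V]{Sohr}. This theorem uses only the ellipticity of $\Delta_\delta$. Thus (b) holds.

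If $U_0\in\cY$, Propositions~\ref{prop:Lq} and~\ref{prop:gauss} give \eqref{eq:unif} for the smooth approximations and every $T$. For $\delta=0$, Proposition~\ref{prop:compact} and a diagonal argument prove (c).
\end{proof}

\subsection{The three limits}

\begin{proof}[Proof of Theorem~\ref{thm:limits}]
The data are bounded in $L^3$, so \eqref{eq:small} holds for large $n$, and Theorem~\ref{thm:global}~(b) applies. Each $U_n$ is a limit of smooth solutions which satisfy \eqref{eq:M}, with $M$ independent of $n$. The constants in Propositions~\ref{prop:Lq} and~\ref{prop:gauss} do not depend on $\eps$ or $\delta$, so \eqref{eq:unif} holds. The parity condition is preserved by uniqueness. Proposition~\ref{prop:compact} and a diagonal argument give (a) and (b).

If $\delta_n\to\infty$, then \eqref{eq:energy} and Poincar\'e's inequality give $U_n-(\bar v_n,0)\to0$ in $L^2(0,T;L^2)$. The vertical means satisfy
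\[
\partial_t\bar v_n+\dv_H\overline{v_n\otimes v_n}-\Delta_H\bar v_n+\nabla_H\bar p_n=0,\qquad \dv_H\bar v_n=0.
\]
By the Aubin-Lions lemma they are relatively compact in $L^2(0,T;L^2)$. Every limit point is a weak solution of the $2D$ Navier-Stokes equations in the energy class with datum $\bar v_0$. This solution is unique, which proves (c).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:weak}]
Let $\eps_n=\delta_n=1/n$. Let $v_0^n$ be the mollification of $v_0$ at scale $\sqrt{\eps_n}$ with an even kernel, and put
\[
W_0^n=-\eps_n\int_0^z\dv_Hv_0^n\,dz'.
\]
Then $\norm{W_0^n}_q\le C\sqrt{\eps_n}\norm{v_0}_q$ uniformly in $q$. So Theorem~\ref{thm:limits}~(a) applies and gives the first assertion.

For $v_0=\sum_k\pm c_ke_k$, Khinchin's inequality gives $\mathbb E\norm{v_0}_q^q\le(C\sqrt q)^q$, with $C$ independent of $q$. The event $\norm{v_0}_q>eC\sqrt q$ therefore has probability at most $e^{-q}$. By the Borel-Cantelli lemma over integers $q$, almost surely $v_0\in\cY$.
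\end{proof}

\end{document}
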